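\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ep}{\varepsilon}
\newcommand{\df}{\operatorname{def}}

\begin{document}
\title{Connectivity and the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the kernel of the regular representation $C^*(G)\to C^*_r(G)$ is connective for every countable group $G$ with the Haagerup property. Hence $C^*(G)$ is stably finite, and it has no nontrivial projections if $G$ is torsion free. The same method shows that $C^*(G)$ is quasidiagonal if $G$ is residually finite, and that $G$ is connective if and only if it is residually connective.
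\end{abstract}
\maketitle

\section{Introduction}
A separable $C^*$-algebra $A$ is \emph{connective} if there are asymptotically multiplicative, completely positive contractions $\varphi_n:A\to C_0([0,1),B(\ell^2))$ with $\limsup_n\|\varphi_n(a)\|=\|a\|$ for all $a\in A$ \cite[Def.~2.1]{DP2}. Dadarlat and Pennig introduced this notion as a common source of three properties. A connective algebra has no nonzero projections. It is quasidiagonal. If it is also nuclear, then $KK(A,B)$ is the set $[[A,B\otimes\K]]$ of homotopy classes of unsuspended asymptotic morphisms \cite{DP1}. A countable group $G$ is called connective when the augmentation ideal $I(G)=\ker(\iota:C^*(G)\to\C)$ of its full $C^*$-algebra is connective.

The theory has been developed mainly for amenable groups. Torsion free nilpotent groups are connective \cite{DP1}, the Hantzsche-Wendt group is not \cite{DP2}, and Dadarlat and Weld showed that the connective Bieberbach groups are exactly the poly-$\Z$ ones \cite{DW}. For amenable $G$ one can also use Gabe's theorem: a separable exact $C^*$-algebra is connective precisely when its primitive spectrum contains no nonempty compact open set \cite{Gabe}.

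Much less is known without amenability, since $C^*(G)$ fails to be exact already for free groups. Choi proved that $C^*(\F_2)$ has no nontrivial projections and is residually finite dimensional \cite{Choi}. Quasidiagonality of $C^*(G)$ is known for $\F_n\times\F_n$ \cite[Prop.~7.4.5]{BO} and for right-angled Artin groups \cite{Atkinson}. These proofs use the special form of the presentation of $G$. Some restriction on $G$ is needed. If $G$ is infinite and has property (T), then the Kazhdan projection is a nonzero element of the kernel of the regular representation $\lambda:C^*(G)\to C^*_r(G)$, and there are residually finite groups for which $C^*(G)$ is not even finite (Remark~\ref{rem}).

The standard negation of property (T) is the \emph{Haagerup property}: the constant function $1$ is a pointwise limit of positive definite functions on $G$ that vanish at infinity. It holds for amenable groups, Coxeter groups and discrete subgroups of $SO(n,1)$ and $SU(n,1)$ \cite{CCJJV}, for countable subgroups of $GL_2$ over any field \cite{GHW}, and for Thompson's groups \cite{Farley}. By the work of Higson and Kasparov \cite{HK} and Tu \cite{Tu}, such groups satisfy the Baum-Connes conjecture and are $K$-amenable. In particular $\ker\lambda$ has trivial $K$-theory. This does not exclude projections, as the Cuntz algebra $\mathcal O_2$ shows, and it says nothing about finiteness or quasidiagonality of $C^*(G)$.

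Does the Haagerup property account for these properties as well? In view of the Hantzsche-Wendt group, it cannot make $I(G)$ connective, even if $G$ is torsion free. Our main result is that it always makes $\ker\lambda$ connective.

\begin{theorem}\label{thm:main}
Let $G$ be a countable group with the Haagerup property. Then the kernel of $\lambda:C^*(G)\to C^*_r(G)$ is connective. More generally, for every action of $G$ on a separable $C^*$-algebra $A$, the kernel of $A\rtimes G\to A\rtimes_r G$ is connective.
\end{theorem}

A separable $C^*$-algebra is MF if it embeds in some quotient $\prod_m M_{d_m}/\bigoplus_m M_{d_m}$. A countable group is called \emph{MF}, respectively \emph{quasidiagonal}, if it embeds in the unitary group of an MF, respectively quasidiagonal, $C^*$-algebra; see \cite{Dad}. Tikuisis, White and Winter proved that $C^*(G)$ is quasidiagonal for amenable $G$ \cite{TWW}. Thus all residually amenable groups are quasidiagonal. Under the Haagerup property, approximations that merely separate the elements of $G$ can be upgraded to approximations of the universal norm.

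\begin{theorem}\label{thm:qd}
Let $G$ be a countable group with the Haagerup property.
\begin{itemize}
\item[(a)] $C^*(G)$ is quasidiagonal if and only if $G$ is quasidiagonal.
\item[(b)] $C^*(G)$ is MF if and only if $G$ is MF.
\end{itemize}
\end{theorem}

Quasidiagonality passes to increasing unions, and finitely generated linear groups are residually finite. So $C^*(G)$ is quasidiagonal for every linear countable group with the Haagerup property. Examples are the lattices in $SU(n,1)$, the Hilbert modular groups and $SL_2(\mathbb Q)$.

For the next statement we need some terminology. A \emph{window} is a finite set $S\subset G$ with $e\in S=S^{-1}$. A \emph{quasi-representation} of $G$ on a Hilbert space $H$ is a unital completely positive map $\rho:C^*(G)\to B(H)$. Its defect on $S$ is
\[\df_S(\rho)=\max_{s\in S}\|1-\rho(s)^*\rho(s)\|.\]
An \emph{$(S,\ep)$-homotopy} is a point-norm continuous path $(\rho_t)_{t\in[0,1]}$ of quasi-representations on one Hilbert space with $\df_S(\rho_t)\le\ep$ for all $t$.

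\begin{theorem}\label{thm:char}
For a countable group $G$ with the Haagerup property, the following are equivalent.
\begin{itemize}
\item[(i)] $G$ is connective.
\item[(ii)] Homomorphisms to connective groups separate the points of $G$.
\item[(iii)] For each $g\ne e$ there is $c>0$ such that, for every window $S$ and every $\ep>0$, some $(S,\ep)$-homotopy on a separable Hilbert space joins a multiple of $\iota$ to a quasi-representation $\rho$ with $\|\rho(g)-1\|\ge c$.
\end{itemize}
If they hold, then $[[I(G),B\otimes\K]]\cong KK(I(G),B)$ for every separable $C^*$-algebra $B$.
\end{theorem}

By \cite{DP1} and \cite{DW}, condition (ii) holds if $G$ is residually torsion free nilpotent, or residually a poly-$\Z$ Bieberbach group. This covers, for instance, the fundamental groups of closed orientable surfaces. Taking $B=\C$, we see that the $K$-homology of $I(G)$ is then realized by asymptotic representations, as it is for connective amenable groups.

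\begin{corollary}\label{cor}
Let $G$ be a countable group with the Haagerup property.
\begin{itemize}
\item[(a)] $C^*(G)$ is stably finite. More generally, for separable $A$, the full crossed product $A\rtimes G$ is stably finite whenever $A\rtimes_rG$ is.
\item[(b)] If $G$ is torsion free, then $0$ and $1$ are the only projections in $C^*(G)$.
\item[(c)] Every nonempty compact open subset of $\widehat G$ contains a representation that is weakly contained in $\lambda$.
\item[(d)] If $x\in C^*(G)$ and $\|\lambda(x)\|\le r\le\|x\|$, then $\|\pi(x)\|=r$ for some unitary representation $\pi$ of $G$.
\end{itemize}
\end{corollary}

For groups acting properly on trees or on finite dimensional CAT(0) cube complexes, Theorem~\ref{thm:main} can be read off from the explicit norm continuous families of representations in \cite{JV} and \cite{GH}. In general, the families supplied by the Haagerup property are only strongly continuous, and all their members may weakly contain $\iota$. We iterate instead an operation on operator valued positive definite functions which forces exponential decay (Lemma~\ref{lem:decay}). This is the new ingredient. The other steps adapt known ideas. Lemma~\ref{lem:glue} is a variant of Voiculescu's proof that quasidiagonality is homotopy invariant \cite{Voi}. Lemma~\ref{lem:close} is an operator valued form of Godement's theorem on square summable positive definite functions, and Lemma~\ref{lem:tensor} is the usual tensor power trick. The last assertion of Theorem~\ref{thm:char} follows the route of \cite{DP1}, with Fell's absorption principle in place of nuclearity.

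\section{Deformations to the regular representation}\label{sec:2}
In this section we construct the deformations on which all our results rest, and we derive Theorem~\ref{thm:main}.

Quasi-representations are the compressions of unitary representations. Equivalently, they are the positive definite functions $\rho:G\to B(H)$ with $\rho(e)=1$. If $\rho$ is the compression of $\pi$ by a projection $P$, then $\|(1-P)\pi(s)P\|^2=\|1-\rho(s)^*\rho(s)\|$. Therefore
\begin{equation}\label{eq:mult}
\|\rho(xs)-\rho(x)\rho(s)\|\le\|x\|\,\df_S(\rho)^{1/2},\qquad x\in C^*(G),\ s\in S.
\end{equation}
So a sequence of quasi-representations is asymptotically multiplicative exactly when its defects on each window tend to zero. The formula $g\mapsto\rho(g)\otimes\rho'(g)$ defines a quasi-representation $\rho\otimes\rho'$ of defect at most $\df_S(\rho)+\df_S(\rho')$.

Given a window $F$ and $\gamma>0$, we call a quasi-representation $\sigma$ \emph{$(F,\gamma)$-regular} if $\df_F(\sigma)\le\gamma$ and there is a unit vector $\Omega$ with $|\langle\sigma(g)\Omega,\Omega\rangle|\le\gamma$ for all $g\in F\setminus\{e\}$. The regular representation has this property for all $F$ and $\gamma$.

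\begin{theorem}\label{thm:def}
Suppose that $G$ has the Haagerup property. Let $S$ be a window, let $\ep>0$, and let $f$ be a quasi-representation on a separable Hilbert space $H$. Then there are a window $F\supset S$, a number $0<\gamma\le\ep$ and a separable Hilbert space $L$ with the following property. For every $(F,\gamma)$-regular quasi-representation $\sigma$ on a Hilbert space $K$, there are an isometry $V:H\to K\otimes L$ and an $(S,\ep)$-homotopy $(\rho_t)$ on $K\otimes L$ such that
\[\|V^*\rho_0(s)V-f(s)\|\le\ep\quad(s\in S),\qquad\rho_1=\sigma\otimes1_L.\]
If $H$ is finite dimensional, then so is $L$, and $\rho_t(x)-\sigma(x)\otimes1_L$ has finite rank for all $t$ and all $x\in C^*(G)$.
\end{theorem}

The proof uses the following device. An \emph{$(S,\delta)$-tower} is an increasing sequence of Hilbert spaces $H_0\subset H_1\subset\cdots$ together with quasi-representations $f_k$ on $H_k$ such that, for all $k\ge0$ and $s\in S$,
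\begin{itemize}
\item[(T1)] $\|f_{k+1}(s)\xi\|^2\ge(1-\delta)\|\xi\|^2$ for $\xi\in H_k$;
\item[(T2)] $\|P_kf_{k+1}(s)P_k-f_k(s)\|\le\delta$.
\end{itemize}
Here $P_k$ is the projection onto $H_k$, and $f_k(x)$ is extended by zero on $H_k^\perp$. The individual $f_k$ may have large defect. Nevertheless, a tower that stabilizes can be assembled into a homotopy of small defect.

\begin{lemma}\label{lem:glue}
For every $\ep>0$ there is $0<\delta<1$ such that the following holds. Suppose that $(H_k,f_k)$ is an $(S,\delta)$-tower with $(H_k,f_k)=(K,\sigma)$ for all $k>n$. Then there is an $(S,\ep)$-homotopy $(\rho_t)$ on $K$ with $\rho_1=\sigma$ and $\|P_0\rho_0(s)P_0-f_0(s)\|\le\ep$ for $s\in S$. If $H_n$ is finite dimensional, then all the operators $\rho_t(x)-\sigma(x)$ have finite rank.
\end{lemma}

\begin{proof}
Fix an integer $r\ge3$ and put $\alpha=2\sqrt{2r\delta}$, so that $\delta\le\alpha$. We choose $r$ and $\delta$ at the end. For $c\ge0$, cut $K$ into the blocks
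\[R_{c,0}=P_c,\qquad R_{c,i}=P_{c+ir}-P_{c+(i-1)r}\quad(i\ge1),\]
of which only finitely many are nonzero. Define quasi-representations on $K$ by
\[\theta_c(x)=\sum_{i\ge0}R_{c,i}\,f_{c+ir+1}(x)\,R_{c,i},\qquad \rho^{(j)}=\frac1r\sum_{c=j}^{j+r-1}\theta_c.\]
Let $(\rho_t)$ be the piecewise linear path through $\rho^{(0)},\rho^{(1)},\dots,\rho^{(n+1)}$. Since $\theta_c=\sigma$ for $c>n$, the path ends at $\sigma$. By (T2) we have $\|P_0\rho^{(0)}(s)P_0-f_0(s)\|\le r\delta$. For each $c$, the first $i$ with $c+ir>n$ satisfies $1-R_{c,i}\le P_n$ and $f_{c+ir+1}=\sigma$. This gives the assertion about ranks. It remains to bound the defect.

Let $s\in S$, let $m>l$, and let $\xi\in H_l$ be a unit vector. Put $v=f_{l+1}(s)\xi$ and $w=f_m(s)\xi$. Then $\|v\|^2\ge1-\delta$ by (T1), and $\|P_{l+1}w-v\|\le(m-l-1)\delta$ by (T2). As $v\in H_{l+1}$, we get
\[\|w-v\|^2=\|w\|^2-\|v\|^2-2\operatorname{Re}\langle w-v,v\rangle\le2(m-l)\delta.\]
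Thus
\begin{equation}\label{eq:near}
\|(f_m(s)-f_{l+1}(s))P_l\|\le\sqrt{2(m-l)\delta}.
\end{equation}

Now fix $j\ge 0$ and $s\in S$. Set $Q_{j-1}=0$, $Q_j=P_j$ and $Q_l=P_l-P_{l-1}$ for $l>j$. With respect to these layers, the operator
\[T=\sum_{l\ge j}(Q_{l-1}+Q_l+Q_{l+1})f_{l+1}(s)Q_l\]
is tridiagonal, and $\|TQ_l\|\le1$. The difference $(f_{l+1}(s)-T)Q_l$ vanishes for $l=j,j+1$. For $l\ge j+2$ it equals $P_{l-2}f_{l+1}(s)Q_l$, whose adjoint is
\[Q_l\big(f_{l+1}(s^{-1})-f_{l-1}(s^{-1})\big)P_{l-2}.\]
This has norm at most $\sqrt{6\delta}$ by \eqref{eq:near}. Using \eqref{eq:near} once more, we obtain
\begin{equation}\label{eq:T}
\|(f_m(s)-T)Q_l\|\le\alpha\qquad\text{for } j\le l<m\le l+r.
\end{equation}

We first check that $T$ is almost isometric. If $|k-l|>2$, then $Q_kT^*TQ_l=0$. If $|k-l|\le2$, put $m=\max(k,l)+1$. By \eqref{eq:T} and (T1),
\[\|Q_k(T^*T-1)Q_l\|\le2\alpha+\|P_{m-1}(f_m(s)^*f_m(s)-1)P_{m-1}\|\le3\alpha.\]
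Summing over five diagonals gives $\|T^*T-1\|\le15\alpha$.

Next we compare $T$ with $\rho^{(j)}(s)$. For $j\le c<j+r$, each block $R_{c,i}$ is a sum of at most $r$ layers $Q_l$, all of which satisfy $l<c+ir+1\le l+r$. Hence \eqref{eq:T} yields
\[\Big\|\theta_c(s)-\sum_iR_{c,i}TR_{c,i}\Big\|\le r\alpha.\]
For each $l\ge j$, exactly one of these $r$ values of $c$ places a cut between $Q_l$ and $Q_{l+1}$. So the average over $c$ of $\sum_iR_{c,i}TR_{c,i}$ is $T-T'/r$, where $T'$ is the off-diagonal part of $T$ and $\|T'\|\le2$. It follows that $\|\rho^{(j)}(s)-T\|\le r\alpha+2/r$.

Finally, $\rho^{(j+1)}-\rho^{(j)}=(\theta_{j+r}-\theta_j)/r$. So every $\rho$ on the segment from $\rho^{(j)}$ to $\rho^{(j+1)}$ satisfies $\|\rho(s)\xi\|\ge1-(r+15)\alpha-4/r$ for all unit vectors $\xi$. Consequently $\df_S(\rho)\le2(r+15)\alpha+8/r$. Choose $r$ with $8/r\le\ep/2$, and then $\delta$ with $2(r+15)\alpha\le\ep/2$ and $r\delta\le\ep$.
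\end{proof}

The next lemma is the only place in this section where the Haagerup property is used directly. To pass from one level of a tower to the next, we translate by $S$ and orthonormalize. A small admixture of the regular representation bounds the cost of orthonormalization by a constant. Far from the identity, a multiplier that vanishes at infinity beats any constant.

\begin{lemma}\label{lem:decay}
Suppose that $G$ has the Haagerup property. Let $S$ be a window, let $0<\delta<1$, and let $f$ be a quasi-representation on $H$. Then there is an $(S,\delta)$-tower with $(H_0,f_0)=(H,f)$ and $\dim H_k=|S|^k\dim H$ such that
\begin{equation}\label{eq:sum}
\sum_{g\in G}\ \limsup_{k\to\infty}\|f_k(g)\|<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Choose a positive definite function $\phi$ on $G$ that vanishes at infinity, with $\phi(e)=1$ and $|\phi(s)-1|\le\delta/2$ for $s\in S$. Let $\chi_e$ be the characteristic function of $\{e\}$. Suppose that $(H_k,f_k)$ has been constructed, and put
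\[f_k^\sharp(g)=\Big(1-\frac\delta2\Big)\phi(g)f_k(g)+\frac\delta2\,\chi_e(g)1_{H_k}.\]
This is a quasi-representation, and $\|f^\sharp_k(s)-f_k(s)\|\le\delta$ for $s\in S$. Dilate it to a unitary representation $\pi_k$ on a Hilbert space containing $H_k$. Define $W$ on $\bigoplus_{s\in S}H_k$ by $W(\xi_s)_s=\sum_s\pi_k(s)\xi_s$. Then
\begin{equation}\label{eq:gram}
W^*\pi_k(g)W=\big[f_k^\sharp(s^{-1}gt)\big]_{s,t\in S}.
\end{equation}
Taking $g=e$ and using that $\phi f_k$ is positive definite, we see that $W^*W\ge\delta/2$. So $W$ is injective with closed range. Let $H_{k+1}\supset H_k$ be this range, and let $f_{k+1}$ be the compression of $\pi_k$ to $H_{k+1}$. Condition (T1) holds because $\pi_k(S)H_k\subset H_{k+1}$. Condition (T2) holds because the compression of $f_{k+1}$ to $H_k$ is $f_k^\sharp$.

Every unit vector of $H_{k+1}$ has the form $W\zeta$ with $\|\zeta\|^2\le2/\delta$. Hence \eqref{eq:gram} gives
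\[\|f_{k+1}(g)\|\le\frac{2|S|}{\delta}\max_{s,t\in S}\|f_k^\sharp(s^{-1}gt)\|,\qquad g\in G.\]
Put $\beta=1/(2|S|^2)$. Since $\phi$ vanishes at infinity, there is a finite set $E\supset S^2$ such that $|\phi(s^{-1}gt)|\le\beta\delta/(2|S|)$ whenever $g\notin E$ and $s,t\in S$. For such $g,s,t$ we also have $s^{-1}gt\ne e$. Therefore, for all $k$,
\begin{equation}\label{eq:contract}
\|f_{k+1}(g)\|\le\beta\max_{s,t\in S}\|f_k(s^{-1}gt)\|,\qquad g\notin E.
\end{equation}
Let $d(g)$ be the least $j\ge0$ with $g\in S^jES^j$, and let $d(g)=\infty$ if there is none. We have $d(s^{-1}gt)\ge d(g)-1$, and $\|f_k(g)\|\le1$ always. So \eqref{eq:contract} and induction on $k$ give
\[\|f_k(g)\|\le\beta^{\min(k,d(g))}.\]
At most $|E||S|^{2j}$ elements satisfy $d(g)=j$. The sum in \eqref{eq:sum} is thus at most $\sum_{j\ge0}|E||S|^{2j}\beta^j=2|E|$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $f_k$ be quasi-representations on Hilbert spaces $H_k$ satisfying \eqref{eq:sum}. For every window $S$ and every $0<\delta<1$ there are an index $n$, a window $F\supset S$ and $0<\gamma\le\delta$ with the following property. If $\sigma$ is an $(F,\gamma)$-regular quasi-representation on $K$, then some isometry $V:H_n\to K\otimes H_n$ satisfies
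\[\|V^*(\sigma(s)\otimes1)V-f_n(s)\|\le\delta,\qquad s\in S.\]
\end{lemma}

\begin{proof}
Represent $\mathcal B=\prod_kB(H_k)/\bigoplus_kB(H_k)$ faithfully on a Hilbert space $\mathcal H$, and let $f_\infty(g)\in\mathcal B$ be the class of $(f_k(g))_k$. Let $R$ be the right regular representation of $G$. By \eqref{eq:sum}, the series $X=\sum_gR(g)\otimes f_\infty(g)$ converges in norm on $\ell^2(G)\otimes\mathcal H$. Its matrix is $[f_\infty(g^{-1}h)]_{g,h}$, so $X\ge0$. Approximating $X^{1/2}$, we find a finite sum $Y=\sum_gR(g)\otimes b_g$ with $b_g\in\mathcal B$ and $\|Y^*Y-X\|<\delta/8$.

The $(h,g)$ entry of $Y$ is $b_{h^{-1}g}$. Compare the $(e,s)$ entries of $Y^*Y$ and $X$, and lift the finitely many nonzero elements $b_{h^{-1}}$ to the product. For a sufficiently large $n$, we obtain a function $y:G\to B(H_n)$, supported in a finite set $D\ni e$, such that
\begin{equation}\label{eq:y}
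\Big\|f_n(s)-\sum_hy(h)^*y(s^{-1}h)\Big\|<\frac\delta8,\qquad s\in S.
\end{equation}

Put $F=D^{-1}SD$. Let $\sigma$ be $(F,\gamma)$-regular, with unit vector $\Omega$. Define $V_0:H_n\to K\otimes H_n$ by $V_0\xi=\sum_{h\in D}\sigma(h)\Omega\otimes y(h)\xi$. Then
\[V_0^*(\sigma(s)\otimes1)V_0=\sum_{h,h'\in D}\langle\sigma(h^{-1})\sigma(s)\sigma(h')\Omega,\Omega\rangle\,y(h)^*y(h').\]
By \eqref{eq:mult}, the scalar coefficient is within $2\sqrt\gamma+\gamma$ of $\chi_e(h^{-1}sh')$. If $\gamma\le\delta$ is small enough in terms of $y$ and $\delta$, then \eqref{eq:y} gives
\[\|V_0^*(\sigma(s)\otimes1)V_0-f_n(s)\|\le\delta/4,\qquad s\in S.\]
In particular $\|V_0^*V_0-1\|\le\delta/4$. The isometry $V=V_0(V_0^*V_0)^{-1/2}$ is then within $\delta/4$ of $V_0$. Since $\|V_0\|\le2$, it has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:def}]
Take $\delta\le\ep$ as in Lemma~\ref{lem:glue}, and let $(H_k,f_k)$ be the tower of Lemma~\ref{lem:decay}. Let $n$, $F$ and $\gamma$ be given by Lemma~\ref{lem:close}, and set $L=H_n$. Given $\sigma$, use the isometry of that lemma to regard $H_n$ as a subspace of $K\otimes L$. Replace $(H_k,f_k)$ by $(K\otimes L,\sigma\otimes1_L)$ for all $k>n$. The result is again an $(S,\delta)$-tower. Indeed, (T1) holds for $k\ge n$ because $\df_S(\sigma)\le\gamma\le\delta$, and (T2) for $k=n$ is the conclusion of Lemma~\ref{lem:close}. Now apply Lemma~\ref{lem:glue}, and let $V$ be the inclusion of $H_0$.
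\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
Let $J$ be the kernel of $A\rtimes G\to A\rtimes_rG$. Represent $A\rtimes G$ faithfully on a separable Hilbert space $\mathcal H$ by means of a covariant pair $(\pi,U)$. For a quasi-representation $\rho$ on $K$, the formula
\[\widetilde\rho\,(\pi(a)U_g)=\pi(a)U_g\otimes\rho(g)\]
defines a completely positive contraction $A\rtimes G\to B(\mathcal H\otimes K)$. Indeed, if $\pi'$ dilates $\rho$, then $\widetilde\rho$ is a compression of the integrated form of $(\pi\otimes1,U\otimes\pi')$. As in \eqref{eq:mult}, for $z=\pi(a)U_s$ with $s\in S$ we have
\[\|\widetilde\rho(xz)-\widetilde\rho(x)\widetilde\rho(z)\|\le\|x\|\|a\|\df_S(\rho)^{1/2}.\]
If $\rho$ is a multiple of $\lambda$, then $\widetilde\rho$ factors through $A\rtimes_rG$ by Fell's absorption principle, so it vanishes on $J$.

Let $S_n$ be windows increasing to $G$. Apply Theorem~\ref{thm:def} with $f=\iota$, $\sigma=\lambda$, $S=S_n$ and $\ep=1/n$. We get homotopies $(\rho_{n,t})$ on separable Hilbert spaces $K_n$, and isometries $V_n:\C\to K_n$. Then $\varphi_n(x)(t)=\widetilde{\rho}_{n,t}(x)$ defines asymptotically multiplicative, completely positive contractions
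\[\varphi_n:J\to C_0([0,1),B(\mathcal H\otimes K_n)).\]
Since $V_n^*\rho_{n,0}(g)V_n\to1$ for each $g$, we have $(1\otimes V_n)^*\widetilde{\rho}_{n,0}(x)(1\otimes V_n)\to x$ in norm for all $x\in A\rtimes G$. Hence $\|\varphi_n(x)\|\to\|x\|$ for $x\in J$, and $J$ is connective. The first assertion of the theorem is the case $A=\C$. \qed

\section{Quasidiagonal and connective groups}\label{sec:3}
We now apply Theorem~\ref{thm:def} with other choices of $\sigma$. They are produced by the following lemma.

\begin{lemma}\label{lem:tensor}
Given a window $F$ and $\gamma,c>0$, there is $k\ge1$ with the following property. Suppose that for each $g\in F\setminus\{e\}$ we have a quasi-representation $\tau_g$ with $\df_F(\tau_g)\le\gamma/(k|F|)$ and $\|\tau_g(g)-1\|\ge c$. Then
\[\sigma=\bigotimes_{g\in F\setminus\{e\}}(\iota\oplus\tau_g)^{\otimes k}\]
is $(F,\gamma)$-regular.
\end{lemma}

\begin{proof}
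The bound on the defect is clear. Choose a unit vector $\xi_g$ with $\|\tau_g(g)\xi_g-\xi_g\|\ge c/2$. Then $z=\langle\tau_g(g)\xi_g,\xi_g\rangle$ satisfies $|z|\le1$ and $\operatorname{Re}z\le1-c^2/8$. The coefficient of $(\iota\oplus\tau_g)(g)$ at the unit vector $(1\oplus\xi_g)/\sqrt2$ is $(1+z)/2$, and $|(1+z)/2|^2\le1-c^2/16$. Take for $\Omega$ the corresponding tensor product of these vectors, and choose $k$ with $(1-c^2/16)^{k/2}\le\gamma$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:qd}.}
The ``only if'' statements are immediate. For the converses, fix a finite set $X\subset\C[G]$, a window $S$ containing the supports of its elements, and $\ep>0$. Compress a faithful representation of $C^*(G)$ to a finite dimensional subspace so as to obtain $f$ with $\|f(x)\|\ge\|x\|-\ep$ for $x\in X$. Let $F$, $\gamma$ and $L$ be as in Theorem~\ref{thm:def}; here $L$ is finite dimensional. Every $(F,\gamma)$-regular $\sigma$ on $K$ then yields a quasi-representation $\rho_0$ on $K\otimes L$ with
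\begin{equation}\label{eq:norming}
\df_S(\rho_0)\le\ep,\qquad\|\rho_0(x)\|\ge\|x\|-\ep-\ep\|x\|_1\quad(x\in X).
\end{equation}

(a) Recall that a unital $C^*$-algebra is quasidiagonal if and only if it has unital completely positive maps to matrix algebras that are asymptotically multiplicative and asymptotically isometric \cite{Voi}. If $G$ embeds in the unitary group of such an algebra, then these maps provide finite dimensional $\tau_g$ as in Lemma~\ref{lem:tensor}. So we may take $K$ finite dimensional. By \eqref{eq:norming} and the same criterion, $C^*(G)$ is quasidiagonal.

(b) Suppose that $G$ is MF. Passing to subsequences, we find for each $g\in F\setminus\{e\}$ a sequence of maps $u_{g,m}$ from $G$ to unitary matrices which is asymptotically multiplicative in norm and satisfies $\|u_{g,m}(g)-1\|\ge c$, for some $c>0$ independent of $g$ and $m$. Take $k$ as in Lemma~\ref{lem:tensor} and put
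\[v_m=\bigotimes_{g\in F\setminus\{e\}}(\iota\oplus u_{g,m})^{\otimes k}:G\to U(d_m).\]
Let $\omega$ be a free ultrafilter. The norm ultraproduct $\mathcal M=\prod_\omega M_{d_m}$ acts faithfully on the Hilbert space ultraproduct $K=\prod_\omega\C^{d_m}$, and it contains all finite rank operators on $K$. The sequence $(v_m)$ defines a unitary representation $\sigma:G\to\mathcal M$. If $\tau_g$ is the ultraproduct of $(u_{g,m})_m$, then $\sigma$ contains the tensor product in Lemma~\ref{lem:tensor}. Hence $\sigma$ is $(F,\gamma)$-regular.

By the last assertion of Theorem~\ref{thm:def}, $\rho_0$ takes its values in $\mathcal M\otimes B(L)$, which is again an ultraproduct of matrix algebras. Lift the contractions $\rho_0(g)$, $g\in S^2$, and evaluate at a suitable coordinate. By \eqref{eq:mult} and \eqref{eq:norming}, we get contractive matrices $w(g)$ with $w(e)=1$ and
\[\|w(st)-w(s)w(t)\|\le2\sqrt\ep\quad(s,t\in S),\qquad\|w(x)\|\ge\|x\|-2\ep-\ep\|x\|_1\quad(x\in X).\]
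Now let $S$ exhaust $G$, let $X$ exhaust a countable dense subset of $C^*(G)$ contained in $\C[G]$, and let $\ep\to0$. The resulting maps define a representation of $G$ by contractions, hence by unitaries, in some $\prod_nM_{k_n}/\bigoplus_nM_{k_n}$. Its extension to $C^*(G)$ is isometric. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:char}.}
The implication (i) $\Rightarrow$ (ii) is trivial.

(ii) $\Rightarrow$ (iii). Let $g\ne e$ have nontrivial image $g'$ in a connective group $G'$. Let $\varphi_n:I(G')\to C_0([0,1),B(\ell^2))$ be as in the definition of connectivity. Unitize these maps and compose them with $C^*(G)\to C^*(G')$. We obtain paths of quasi-representations of $G$ that end at a multiple of $\iota$, and whose defects on each window tend to zero uniformly along the path. For infinitely many $n$, the $n$-th path passes through some $\rho$ with $\|\rho(g)-1\|\ge\|g'-1\|/2$.

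(iii) $\Rightarrow$ (i). Form the tensor product of Lemma~\ref{lem:tensor} along the homotopies given by (iii). This shows that for all $F$ and $\gamma$ there is an $(F,\gamma)$-regular $\sigma$, on a separable Hilbert space, which is $(F,\gamma)$-homotopic to a multiple of $\iota$. Use this $\sigma$ in Theorem~\ref{thm:def} and concatenate the two paths. We conclude that
\begin{itemize}
\item[$(*)$] for all $f$, $S$ and $\ep$ as in Theorem~\ref{thm:def}, that theorem holds with a multiple of $\iota$, on a separable Hilbert space, as the endpoint $\rho_1$.
\end{itemize}
Take for $f$ a faithful representation of $C^*(G)$, let $S$ exhaust $G$ and let $\ep\to0$. The restrictions of these paths to $I(G)$ show that $I(G)$ is connective.

\smallskip
Assume now that (i)--(iii) hold. Write $I=I(G)$, and define $j:I\to I\otimes\K$ by $j(a)=a\otimes e_{11}$. Dadarlat and Loring proved that if $[[j]]$ has an additive inverse in $[[I,I\otimes\K]]$, then $[[I,B\otimes\K]]\cong E(I,B)$ for all separable $B$ \cite[Thm.~4.3]{DL}. Moreover, $C^*(G)$ is $KK$-equivalent to a commutative $C^*$-algebra \cite[Prop.~10.7]{Tu}. Hence $KK(C^*(G),B)\to E(C^*(G),B)$ is bijective, and by split exactness the same is true for $I$. So it suffices to find an inverse of $[[j]]$. We do this in three steps.

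\smallskip
\emph{Step 1: a path of maps to the multiplier algebra.}
Suppose that $f$ is a unitary representation in Theorem~\ref{thm:def} or in $(*)$. Then $\|\rho_0(s)V-Vf(s)\|\le\sqrt{2\ep}$ for $s\in S=S^{-1}$. So $\rho_0$ is within $2\sqrt{2\ep}$ on $S$ of $f\oplus\eta$, where $\eta$ is the compression of $\rho_0$ to $(VH)^\perp$. After shrinking $\ep$ and adding a line segment to the path, we may assume that $\rho_0=f\oplus\eta$. Thus, for any $S$ and $\ep$, there are $(S,\ep)$-homotopies
\[\iota\oplus\eta_1\simeq\lambda\otimes1_L,\qquad(\lambda\otimes1_L)\oplus\eta_2\simeq\text{a multiple of }\iota.\]

A quasi-representation $\rho$ on $K$ gives two unital completely positive maps from $C^*(G)$ to the adjointable operators on the Hilbert $I$-module $I\otimes K$. They are $\mathrm{id}\otimes\rho:g\mapsto g\otimes\rho(g)$ and $1\otimes\rho:g\mapsto1\otimes\rho(g)$, and their defects are at most that of $\rho$. The first homotopy joins $\mathrm{id}\oplus(\mathrm{id}\otimes\eta_1)$ to $\mathrm{id}\otimes\lambda\otimes1_L$. The unitary $U(a\otimes\delta_h)=ha\otimes\delta_h$ on $I\otimes\ell^2(G)$ conjugates $1\otimes\lambda$ to $\mathrm{id}\otimes\lambda$, and $U\oplus U^*$ is connected to $1$ in norm. So, after adding a trivial summand, we can continue the path to $1\otimes\lambda\otimes1_L$. Finally, add the summand $1\otimes\eta_2$ and follow the second homotopy.

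The outcome is a point-norm continuous path of unital completely positive maps $\Theta_t:C^*(G)\to M(I\otimes\K)$, of defect at most $\ep$ on $S$, such that
\[\Theta_1|_I=0,\qquad j(a)\Theta_0(b)=j(ab)\quad(a,b\in I).\]

\smallskip
\emph{Step 2: cutting down to $I\otimes\K$.}
Let $X$ be a finite self-adjoint subset of the unit ball of $I$, and let $\ep>0$. By Step 1 we may arrange that $\|\Theta_t(ab)-\Theta_t(a)\Theta_t(b)\|\le\ep$ for $a,b\in X$ and all $t$. Choose $0=t_0<\dots<t_N=1$ so that $\Theta_t(a)$ varies by at most $\ep$ on each subinterval, for all $a\in X$. From an approximate unit of $I\otimes\K$ that is quasicentral for all the $\Theta_t(I)$, select commuting elements $u_0\le\dots\le u_{N-1}$ with $u_{i+1}u_i=u_i$. Put $u_{-1}=0$, $u_N=1$ and $d_i=(u_i-u_{i-1})^{1/2}$. Define
\[\psi_t(a)=\sum_{i=0}^Nd_i\,\Theta_{t,i}(a)\,d_i,\qquad\text{where }\Theta_{t,i}=\Theta_{\max(t,t_i)},\quad a\in I.\]
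The term with $i=N$ vanishes, so $\psi_t$ maps $I$ into $I\otimes\K$. Also $\psi_1=0$.

We have $\sum_id_i^2=1$, and $d_id_k=0$ for $|i-k|\ge2$. If the $u_i$ are taken far enough out, then for $a,b\in X$ and all $t$, the element $\psi_t(a)\psi_t(b)-\psi_t(ab)$ is within $\ep$ of
\[\sum_{|i-k|\le1}d_id_k\big(\Theta_{t,i}(a)\Theta_{t,k}(b)-\Theta_{t,i}(ab)\big)d_kd_i.\]
This sum has norm at most $2\ep$, since $\sum_{i,k}(d_id_k)^2=1$. Taking $u_0$ far enough out also ensures that $\|j(a)\psi_0(b)-j(ab)\|\le\ep$. Consequently $\eta=\psi_0-j$ is almost multiplicative on $X$ and almost orthogonal to $j$ there, with errors $O(\ep)$. Rotating $\eta$ into the second corner of $M_2(I\otimes\K)$ joins $\psi_0\oplus0$ to $j\oplus\eta$, again with errors $O(\ep)$.

Letting $X$ grow and $\ep\to0$, we obtain uniformly bounded, linear, self-adjoint maps $\eta_n:I\to I\otimes\K$ and paths $h_n$ from $j\oplus\eta_n$ to $0$. These are asymptotically multiplicative, uniformly along the paths.

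\smallskip
\emph{Step 3: a continuous parameter.}
This argument is due to Thomsen; compare \cite{DP1}. The paths $h_{n+1}$ and $h_n$, together with rotations, give
\[\eta_n\simeq\eta_n\oplus j\oplus\eta_{n+1}\simeq\eta_{n+1}.\]
So $(\eta_n)$ extends to an asymptotic morphism $(\eta_t)_{t\ge1}$. At each integer time $n$, insert into $j\oplus\eta_t$ the path $h_n$ followed by its reverse. This does not change the homotopy class, and after reparametrization it produces an asymptotic morphism $\kappa$ that is a concatenation of loops based at $0$. Let $\bar\kappa$ be obtained by running each loop backwards. The direct sum of two loops is homotopic, relative to the endpoints, to their concatenation, by means of reparametrizations and scalar rotations. Hence $[[\kappa\oplus\bar\kappa]]=0$, and $[[\eta\oplus\bar\kappa]]$ is an inverse of $[[j]]$. \qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor}.}
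Let $J$ be the kernel of $A\rtimes G\to A\rtimes_rG$. By Theorem~\ref{thm:main}, applied to $M_n(A)$, no $M_n(J)$ contains a nonzero projection.

(a) Let $v$ be an isometry in a matrix algebra over the unitization of $A\rtimes G$. If $A\rtimes_rG$ is stably finite, then $1-vv^*$ is a projection over $J$, so it vanishes. This applies to $A=\C$ because $C_r^*(G)$ has a faithful trace.

(b) By \cite{HK}, $G$ satisfies the Baum-Connes conjecture. As $G$ is torsion free, it follows that $C^*_r(G)$ has no nontrivial projections; see \cite{Valette}. So if $p\in C^*(G)$ is a projection, then $p$ or $1-p$ lies in $\ker\lambda$ and is therefore zero.

(c) A compact open subset of $\widehat G$ that avoids the reduced dual determines a compact open subset of $\operatorname{Prim}(\ker\lambda)$. Since $\ker\lambda$ is connective, this set is empty by \cite[Prop.~2.7(i)]{DP2}.

(d) We may assume that $r<\|x\|$. Apply Theorem~\ref{thm:def} with $f$ a faithful representation of $C^*(G)$, $\sigma=\lambda$, $\ep=1/n$ and windows increasing to $G$. The resulting paths $(\rho_{n,t})$ on $K_n$ satisfy $\|\rho_{n,0}(x)\|\to\|x\|$ and $\|\rho_{n,1}(x)\|=\|\lambda(x)\|$. So for large $n$ there is $t_n$ with $\|\rho_{n,t_n}(x)\|=r$. The maps $\rho_{n,t_n}$ define a unital $*$-homomorphism $\pi:C^*(G)\to\prod_nB(K_n)/\bigoplus_nB(K_n)$ with $\|\pi(x)\|=r$. \qed

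\begin{remark}\label{rem}
The Haagerup property cannot be omitted from Theorem~\ref{thm:qd} or from Corollary~\ref{cor}(a). Consider the residually finite group $G=\Z[1/2]^3\rtimes(SL_3(\Z)\times\langle t\rangle)$, where $t$ acts as multiplication by $2$. The subgroup $\Gamma=\Z^3\rtimes SL_3(\Z)$ has property (T), and $t\Gamma t^{-1}\subsetneq\Gamma$. The Kazhdan projection $p$ of $\Gamma$ therefore satisfies $p\le tpt^{-1}$. The inequality is strict, as one sees in $\ell^2(G/t\Gamma t^{-1})$. So $C^*(G)$ is not finite. This way of compressing a Kazhdan projection is known from the recent constructions of non-MF groups. Corollary~\ref{cor}(a) shows that nothing of the kind can occur in a group with the Haagerup property.

Theorem~\ref{thm:qd} does not decide which groups with the Haagerup property are MF or quasidiagonal. It shows that for these groups the question about $G$ and the question about $C^*(G)$ have the same answer.
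\end{remark}

\end{document}
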